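\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\hmu}{\widehat\mu}
\newcommand{\hnu}{\widehat\nu}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
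\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Crit}{Crit}

\begin{document}

\title[Strong positive recurrence in any dimension]{Strong positive recurrence for smooth diffeomorphisms in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Buzzi, Crovisier and Sarig proved that $C^\infty$ surface diffeomorphisms with positive entropy are strongly positively recurrent (SPR), so that their measures of maximal entropy mix exponentially up to a period. We extend this to all dimensions: a $C^\infty$ diffeomorphism is SPR as soon as its ergodic measures of maximal entropy are hyperbolic and their unstable conditional measures give no mass to smooth hypersurfaces. It follows that every entropy-hyperbolic $C^\infty$ diffeomorphism is SPR, and that a generic $C^\infty$ diffeomorphism with positive entropy is SPR if and only if its measures of maximal entropy are hyperbolic. Without genericity this equivalence fails in every dimension $d\ge4$.
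\end{abstract}

\maketitle
\tableofcontents

\section{Non-Degenerate Measures and Main Results}

\subsection{Introduction}
Buzzi, Crovisier and Sarig \cite{BCS3} isolated a form of hyperbolicity, \emph{strong positive recurrence} (SPR), under which the measures of maximal entropy (MME) of a diffeomorphism have the statistical properties familiar from Anosov systems. These consequences hold in every dimension. Their main theorem, that smoothness and positive entropy imply SPR, is specific to surfaces.

In higher dimension one obstruction is evident: the MME of an SPR diffeomorphism have no zero Lyapunov exponent. We show that for $C^\infty$ maps there is only one further obstruction, and that it disappears for generic maps.

\begin{theorem}\label{t.main}
Let $f$ be a $C^\infty$ diffeomorphism with positive topological entropy on a closed manifold of any dimension. Suppose that every ergodic MME is hyperbolic, and that its unstable conditional measures give no mass to smooth hypersurfaces of the unstable manifolds. Then $f$ has finitely many ergodic MME. For each of them there is $p\ge1$ such that its $f^p$-ergodic components $\mu'$ have the following property. For every $\beta\in(0,1]$ there are $C>0$ and $\theta\in(0,1)$ such that
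$$
\Big|\int\varphi\cdot(\psi\circ f^{pn})\,d\mu'-\int\varphi\,d\mu'\int\psi\,d\mu'\Big|\le C\|\varphi\|_\beta\|\psi\|_\beta\,\theta^n
$$
for all $n\ge0$ and all $\beta$-H\"older functions $\varphi,\psi$.
\end{theorem}

On surfaces both hypotheses are automatic, and we recover the theorem of \cite{BCS3}. In any dimension, the second hypothesis follows from the first for generic $f$ (Theorem~\ref{t.generic}), and both hold for Buzzi's entropy-hyperbolic diffeomorphisms (Theorem~\ref{t.EH}). The best earlier result for general diffeomorphisms in higher dimension, due to Burguet, Liao and Tong \cite{BLT}, requires the entropy to exceed a growth rate of the derivative. Theorem~\ref{t.main} covers that case and has no such threshold; see \S\ref{s.history}.

\subsubsection*{Standing Assumptions and Notation}
$M$ is a closed connected manifold of dimension $d\ge2$, embedded in a Euclidean space and given the induced metric. Diffeomorphisms are $C^\infty$, and $\Diff^\infty(M)$ has the $C^\infty$ topology. Convergence of measures is weak-$*$. Given $f$, we put $L:=1+\log\sup\|Df\|$.

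The Lyapunov exponents at $x$ are $\lambda^1(x)\ge\dots\ge\lambda^d(x)$. The number of positive ones is $i(x)$ and their sum is $\Lambda^+(x)$. For an invariant probability $\mu$ we write $\lambda^j(\mu)$ and $\Lambda^+(f,\mu)$ for the integrals, and $h(f,\mu)$ for the entropy. If $\mu$ is ergodic, $i(\mu)$ is the almost sure value of $i(x)$. A measure is \emph{hyperbolic} if almost every point has no zero exponent. The sets
$$
W^u(x):=\{y:\limsup_{n\to\infty}\tfrac1n\log d(f^{-n}x,f^{-n}y)<0\}
$$
partition $M$. For almost every $x$, $W^u(x)$ is an injectively immersed $C^\infty$ copy of $\R^{i(x)}$, tangent at $x$ to the unstable Oseledets space $E^u(x)$.

\subsection{Strong Positive Recurrence and Non-Degeneracy}
We recall the definitions of \cite{BCS3}. A set $\Lambda$ is a \emph{$(\chi,\eps)$-Pesin block} if there are a constant $K$ and splittings $E^s\oplus E^u$ along the orbits of its points such that
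$$
\|Df^j|_{E^s(f^ny)}\|,\ \|Df^{-j}|_{E^u(f^ny)}\|\le Ke^{-\chi j+\eps|n|}\qquad(y\in\Lambda,\ n\in\Z,\ j\ge0).
$$
The map $f$ is \emph{SPR} if, for some $\chi>0$ and every $\eps>0$, one can find a Borel $(\chi,\eps)$-Pesin block $\Lambda$, $\tau>0$ and $h_0<\htop(f)$ such that $\nu(\Lambda)>\tau$ for all ergodic $\nu$ with $h(f,\nu)>h_0$.

Let $\mu$ be ergodic with $i(\mu)\ge1$, and let $\mu_x$ be its conditional measures for a measurable partition subordinate to $W^u$ (see \S\ref{s.partition}).

\begin{definition}
The measure $\mu$ is \emph{non-degenerate} if for $\mu$-a.e.\ $x$ we have $\mu_x(S)=0$ for every $C^\infty$ submanifold $S\subset W^u(x)$ of codimension one. All other ergodic measures, including those with $i(\mu)=0$, are \emph{degenerate}.
\end{definition}

The choice of the partition is irrelevant, since two choices give conditional measures which are proportional on the intersections of atoms. When $i(\mu)=1$, hypersurfaces are discrete sets, and non-degeneracy means positive entropy (Remark~\ref{r.positive}).

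\begin{maintheorem}\label{t.SPR}
If every ergodic MME of $f\in\Diff^\infty(M)$ is hyperbolic and non-degenerate, then $f$ is SPR. Moreover, this hypothesis defines an open subset of $\Diff^\infty(M)$.
\end{maintheorem}

This is proved in \S\ref{s.SPR}. Theorem~\ref{t.main} follows from it and from the theory in \cite[\S1.5 and \S11]{BCS3}: a $C^{1+}$ SPR diffeomorphism with positive entropy has finitely many ergodic MME, and each is exponentially mixing up to a period. That theory also gives large deviations and the almost sure invariance principle.

SPR is symmetric under $f\mapsto f^{-1}$, so stable manifolds may be used instead. In particular, when $d=3$ and $\htop(f)>0$, it suffices that the ergodic MME be hyperbolic with a common value of $i(\mu)$.

\subsection{Generic Diffeomorphisms}
For generic maps, the obvious necessary condition for SPR is sufficient.

\begin{maintheorem}\label{t.generic}
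There is a residual set $\cG\subset\Diff^\infty(M)$ such that $f\in\cG$ with $\htop(f)>0$ is SPR if and only if all its ergodic MME are hyperbolic.
\end{maintheorem}

The set $\cG$ is defined in \S\ref{s.generic} by explicit conditions of Kupka--Smale type. By the openness in Theorem~\ref{t.SPR}, the proof also shows that SPR holds on an open and dense part of any open set of diffeomorphisms with positive entropy and hyperbolic MME. Genericity cannot be omitted:

\begin{proposition}\label{p.example}
For every $d\ge4$ there is a $C^\infty$ diffeomorphism of a closed $d$-manifold which has positive entropy, has only hyperbolic invariant measures, and is not SPR.
\end{proposition}

We do not decide whether genericity is needed when $d=3$, nor whether the MME of a generic map with positive entropy are hyperbolic.

\subsection{Entropy-Hyperbolic Diffeomorphisms}
Here is a sufficient condition that does not mention measures. Let $h^j(f)$ be the supremum of the topological entropies $\htop(f,\Delta)$, defined by spanning sets, of the compact embedded $C^\infty$ discs $\Delta$ of dimension at most $j$. Following Buzzi \cite{Buz}, call $f$ \emph{entropy-hyperbolic} if for some $1\le k\le d-1$,
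\begin{equation}\label{e.EH}
h^{k-1}(f)<\htop(f)\quad\text{and}\quad h^{d-k-1}(f^{-1})<\htop(f).
\end{equation}
The variants of $h^j$ in \cite{Buz}, which use singular discs or uniform families of discs, are at least as large as ours. On surfaces, \eqref{e.EH} just says that $\htop(f)>0$. It should not be confused with property (EH) of \cite{BCS3}, recalled in \S\ref{s.proofA}.

\begin{maintheorem}\label{t.EH}
Every entropy-hyperbolic $C^\infty$ diffeomorphism satisfies the hypothesis of Theorem~\ref{t.SPR}, and is therefore SPR.
\end{maintheorem}

\subsection{Continuity of Exponents}
The SPR statements above all rest on the following theorem, in which the limit measure need not be ergodic or hyperbolic.

\begin{maintheorem}\label{t.continuity}
Let $f_n\to f$ in $\Diff^\infty(M)$, and let $\nu_n$ be $f_n$-invariant probabilities which converge to $\mu$. Suppose that almost every ergodic component of $\mu$ is non-degenerate. Then
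$$
h(f_n,\nu_n)\to h(f,\mu)\quad\Longrightarrow\quad\Lambda^+(f_n,\nu_n)\to\Lambda^+(f,\mu).
$$
\end{maintheorem}

\subsection{Equilibrium States}
Given a continuous $\phi:M\to\R$, one says that $f$ is \emph{SPR for $\phi$} if the definition of SPR holds with the pressure $h(f,\nu)+\int\phi\,d\nu$ and its supremum in place of $h(f,\nu)$ and $\htop(f)$.

\begin{maintheorem}\label{t.equilibrium}
If all ergodic equilibrium measures of $\phi$ are hyperbolic and non-degenerate, then $f$ is SPR for $\phi$. If $f\in\cG$ and $\phi$ is H\"older continuous, it suffices that they be hyperbolic with positive entropy.
\end{maintheorem}

\subsection{Historical Context}\label{s.history}
Entropic continuity of Lyapunov exponents was discovered for $C^\infty$ surface diffeomorphisms by Buzzi, Crovisier and Sarig \cite{BCS2}, and extended to finite smoothness by Burguet \cite{Bur2}. Further SPR results on surfaces are in \cite{BLY,LuY}. Our proof does not use these theorems. It does use the criterion of \cite{BCS3} which derives SPR from properties of the exponents.

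In higher dimension, Burguet, Liao and Tong \cite{BLT} consider the second largest, $\lambda_{\sec}(f)$, of the rates
$$
\lambda_j(f):=\lim_{n\to\infty}\tfrac1n\log\sup\|\wedge^jDf^n\|,\qquad 0\le j\le d-1.
$$
They prove the conclusion of Theorem~\ref{t.continuity} when almost every ergodic component of $\mu$ has entropy above $\lambda_{\sec}(f)$, and SPR when $\htop(f)>\lambda_{\sec}(f)$. At a fixed unstable dimension $k$, their argument uses only $\lambda_{k-1}(f)$. They also prove upper semi-continuity of the number of ergodic MME, which we do not discuss. Delplanque and Li \cite{DL} have related results for non-invertible maps.

The condition of \cite{BLT} forces the unstable conditional measures to have dimension greater than $k-1$, so it implies ours (\S\ref{s.large}). Non-degeneracy allows arbitrarily small dimension. For instance, Theorem~\ref{t.SPR} applies to all small perturbations of any product of two surface diffeomorphisms with positive entropy (\S\ref{s.products}).

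Entropy-hyperbolicity was introduced in \cite{Buz}. Buzzi and Fisher \cite{BF} asked whether, in the presence of a corresponding dominated splitting, it implies that there are finitely many ergodic MME. Theorem~\ref{t.EH} gives this for $C^\infty$ maps, without any splitting.

Several ideas below come from earlier work. Trees of Yomdin charts \cite{Yom,Gro} are the main tool of \cite{Bur2,BOB,BLT}. The argument in \S\ref{s.dichotomy} is modeled on the proofs that self-similar measures decay near hyperplanes, as in Kleinbock, Lindenstrauss and Weiss \cite{KLW}. The algebraic study of conditional measures in normal form coordinates comes from measure rigidity, see \cite{BEFR}. Lemma~\ref{l.sard} follows the classical proof of Sard's theorem. The example in \S\ref{s.example} is a dissipative relative of a sharpness example in \cite{BLT}.

\subsection{Guide to the Paper}
Section~\ref{s.prelim} collects facts on unstable manifolds. In \S\ref{s.critical} we show that, for a non-degenerate measure, the typical critical values of a smooth map into an unstable manifold carry less than full entropy. The gap does not shrink as the smoothness $r$ grows. In \S\ref{s.charts} we record the Yomdin chart seen by a $\nu_n$-typical point and pass to the limit, at an entropy cost $O(1/r)$. This gives a random smooth map into an unstable manifold of $\mu$, with a marked point. If that point is regular, the exponents pass to the limit; if it is critical, entropy is lost. Section~\ref{s.SPR} deduces Theorems~\ref{t.continuity} and~\ref{t.SPR}, \S\ref{s.checking} proves Theorems~\ref{t.EH} and~\ref{t.generic}, and \S\ref{s.examples} contains the examples.

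\section{Preliminaries on Unstable Manifolds}\label{s.prelim}

In this section and the next, $\mu$ is ergodic, $k:=i(\mu)\ge1$, $h:=h(f,\mu)$, and we fix $0<\lambda<\lambda^k(\mu)$. On an unstable manifold, the topology, diameters and gradients are the intrinsic ones. For a finite partition $\cP$ we write $\cP^N:=\bigvee_{j=0}^{N-1}f^{-j}\cP$. Bowen balls are $B_N(z,\delta):=\{y:d(f^jy,f^jz)<\delta,\ 0\le j<N\}$.

\subsection{Subordinate Partitions}\label{s.partition}
By \cite{LS} and \cite[Lemma 3.1.1 and Cor.~5.3]{LY1} there is a measurable partition $\xi$ with the first two properties below. We put $\xi_n:=f^{-n}\xi$ and denote the conditional measure on $\xi(x)$ by $\mu_x$.
\begin{enumerate}
\item[(P1)] $\xi_1$ refines $\xi$. For a.e.\ $x$, the atom $\xi(x)$ is a relatively compact neighborhood of $x$ in $W^u(x)$.
\item[(P2)] $H_\mu(\xi_1|\xi)=h$. Hence $\xi_n$ is countable modulo $\mu_y$, the map $f^n$ sends $\mu_y(\,\cdot\,|\xi_n(y))$ to $\mu_{f^ny}$, and $-\frac1n\log\mu_y(\xi_n(y))\to h$, for a.e.\ $y$.
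\item[(P3)] For a.e.\ $y$ and all large $n$, $\diam\xi_n(y)\le e^{-\lambda n}$.
\end{enumerate}
To see (P3), take $\lambda<\lambda'<\lambda^k(\mu)$. The function $K(y):=\sup_ne^{\lambda'n}\diam f^{-n}(\xi(y))$ is finite a.e. Fix $K_0$ with $\mu(K\le K_0)>0$, and let $n'\le n$ be the last time with $K(f^{n'}y)\le K_0$. Then $\diam\xi_n(y)\le K_0e^{-\lambda'n'}$, and $n'/n\to1$ a.e.

\begin{remark}\label{r.positive}
By (P2) and (P3), $\mu_x$ is a Dirac mass if $h=0$, and has no atoms if $h>0$. So a non-degenerate measure has $h>0$, and then $k<d$ by Ruelle's inequality for $f^{-1}$. If $k=1$, non-degeneracy is equivalent to $h>0$.
\end{remark}

\subsection{Normal Forms}
The following is contained in \cite[Thm 2.5 and Cor.~2.4]{KS}, applied to $f^{-1}$; see also \cite{Mel}. The degree is bounded independently of $n$ because invertible sub-resonance polynomials are closed under composition and inversion.

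\begin{theorem}[Kalinin--Sadovskaya]\label{t.normal}
There are an integer $D_0$, an invariant set $X_0$ of full measure, and a measurable family of $C^\infty$ diffeomorphisms $\cH_x:W^u(x)\to\R^k$, $x\in X_0$, as follows. If $x,y\in X_0$, $n\in\Z$ and $y\in W^u(f^nx)$, then $\cH_y\circ f^n\circ\cH_x^{-1}$ is a polynomial map of degree at most $D_0$.
\end{theorem}

\subsection{Local Entropy}
We need a standard consequence of (P2), for Bowen balls of the ambient metric.

\begin{lemma}\label{l.local}
For a.e.\ $x$, every Borel set $S$ with $\mu_x(S)>0$ has a Borel subset $S'$ such that $\mu_x(S')>0$ and
$$
\lim_{\delta\to0}\liminf_{N\to\infty}-\tfrac1N\log\sup_{z\in M}\mu_x\big(S'\cap B_N(z,\delta)\big)\ge h.
$$
In particular $\htop(f,S)\ge h$.
\end{lemma}

\begin{proof}
Fix $\eta>0$. Since $H_\mu(\xi_1|\xi)<\infty$, there is a finite partition $\cP$ with $\mu(\partial\cP)=0$ and $H_\mu(\xi_1|\xi\vee\cP)<\eta$. Let $w(y):=\mu_y(\xi_1(y)\,|\,\cP(y))$ and $w_N:=\prod_{j<N}w\circ f^j$. The value $w_N(y)$ depends only on $\xi_N(y)$ and $\cP^N(y)$. By induction on $N$, within one atom of $\xi\vee\cP^N$ the sum of these values over the atoms of $\xi_N$ is at most $1$.

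Let $T_N$ be the set of $y$ such that $w_N(y)\ge e^{-\eta N}$, $\mu_y(\xi_N(y))\le e^{-N(h-\eta)}$, and $B_N(y,2\delta)$ meets at most $e^{\eta N}$ elements of $\cP^N$. The last number is at most $|\cP|^v$, where $v$ counts the times $j<N$ with $d(f^jy,\partial\cP)\le2\delta$. So if $\delta=\delta(\eta)$ is small, the ergodic theorem shows that a.e.\ point lies in $T_N$ for all large $N$. Multiplying the three bounds gives
$$
\mu_x(T_N\cap B_N(z,\delta))\le e^{-N(h-3\eta)}\qquad\text{for all }z.
$$
Do this for $\eta=1/l$, $l\ge1$, obtaining sets $T^l_N$. Take $S':=S\cap\bigcap_l\bigcap_{N\ge N_l}T^l_N$, with the $N_l$ so large that $\mu_x(S')>0$.
\end{proof}

\section{The Entropy of Critical Values}\label{s.critical}

Fix an integer $q\ge3L/\lambda$. For $R\ge1$, let $\cF_R$ be the set of $C^q$ functions $\psi:\R^k\to\R$ such that $|\nabla\psi|\ge1$ and $\|D^j\psi\|\le R$ everywhere, for $1\le j\le q$.

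\subsection{A Dichotomy for Conditional Measures}\label{s.dichotomy}

\begin{proposition}\label{p.dichotomy}
\begin{enumerate}
\item[(a)] If $\mu$ is degenerate, then for a.e.\ $x$ there is a non-zero polynomial $P$ such that $P\circ\cH_x$ vanishes on $\supp\mu_x$.
\item[(b)] If $\mu$ is non-degenerate, there are $\alpha>0$ and measurable sets $K_1\subset K_2\subset\cdots$ with $\mu(K_j)\to1$, as follows. For a.e.\ $x$ and all $j,R$, there is $C$ such that
$$
\mu_x\big(K_j\cap\{|\psi\circ\cH_x|\le\rho\}\big)\le C\rho^\alpha\qquad(\psi\in\cF_R,\ \rho>0).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
The conclusion of (a) implies degeneracy, because $\{P=0\}$ is covered by the finitely many hypersurfaces $\{\partial^aP=0,\ \nabla\partial^aP\ne0\}$. The conclusion of (b) implies non-degeneracy. Indeed, a hypersurface of $\R^k$ is locally a graph, so it is covered by the zero sets of countably many functions in $\bigcup_R\cF_R$. It therefore suffices to show that one of the two conclusions holds.

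For a polynomial $P$ and $m\ge1$, let $Z_m(x,P)$ be the union of the atoms of $\xi_m$ which meet the set
$$
\big\{y\in\xi(x):\ m\,|P\circ\cH_x(y)|<|\nabla(P\circ\cH_x)(y)|\big\}
$$
in positive $\mu_x$-measure. Put
$$
\kappa_m(x):=\sup\{\mu_x(Z_m(x,P)):\deg P\le qD_0\}.
$$
Since the inequality above is strict, $\mu_x(Z_m(x,P))$ is lower semi-continuous in $P$. So the supremum can be taken over rational polynomials, and $\kappa_m$ is measurable.

\smallskip
\noindent\emph{Case 1: $\kappa_m=1$ a.e., for all $m$.} For a typical $x$, choose polynomials $P_m$ with coefficient vectors of norm one and $\mu_x(Z_m(x,P_m))\ge1-2^{-m}$. Let $P\ne0$ be a limit point of $(P_m)$. By the Borel--Cantelli lemma, $\mu_x$-a.e.\ $y$ lies in $Z_m(x,P_m)$ for all large $m$. The gradients of $P_m\circ\cH_x$ are uniformly bounded on $\xi(x)$, so $|P_m\circ\cH_x|=O(1/m)$ at some point of $\xi_m(y)$. By (P3), $P\circ\cH_x(y)=0$. This is the conclusion of (a).

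\smallskip
\noindent\emph{Case 2: $\mu(\kappa_m\le\kappa)>0$ for some $m$ and some $\kappa\in(0,1)$.} The set
$$
G:=\{x:\mu_x(X_0\cap\{\kappa_m\le\kappa\})>0\}
$$
is a union of atoms of $\xi$, and $\gamma:=\mu(G)/2>0$. Let $K_j$ be the set of $y$ such that for every $n\ge j$ we have $\diam\xi_n(y)\le e^{-\lambda n}$, and $f^ly\in G$ for at least $\gamma n$ integers $l\in[n,2n)$. Then $\mu(K_j)\to1$.

Fix a typical $x$, numbers $j,R$, and $\psi\in\cF_R$. The constants $C$ below, and the meaning of ``$n$ large'', depend only on $x,j,R$. For $n$ large let
$$
Y:=\xi(x)\cap K_j\cap\{|\psi\circ\cH_x|\le e^{-q\lambda n}\},
$$
and let $Y_l$ be the union of the atoms of $\xi_l$ which meet $Y$ in positive $\mu_x$-measure. The sets $Y_l$ decrease and contain $Y$ modulo $\mu_x$. We claim that
\begin{equation}\label{e.porous}
\mu_x(Y_{l+m}\,|\,A)\le\kappa\quad\text{if $n\le l<2n$, $A\in\xi_l$, $A\subset Y_l$ and $f^lA\subset G$.}
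\end{equation}

Since $A$ meets $K_j$, the set $\cH_x(A)$ has diameter at most $Ce^{-\lambda n}$. Let $P$ be the Taylor polynomial of $\psi$ of degree $q-1$ at a point of this set. Then $|\nabla P|\ge\frac12$ on $\cH_x(A)$, and $|P|\le Ce^{-q\lambda n}$ on $\cH_x(A\cap Y)$. So $\Phi:=P\circ\cH_x\circ f^{-l}$ satisfies
$$
|\Phi|\le Ce^{-3Ln}\quad\text{and}\quad|\nabla\Phi|\ge C^{-1}e^{-2Ln}\qquad\text{on }f^l(A\cap Y).
$$
For $n$ large, $m|\Phi|<|\nabla\Phi|$ there. Now $f^lA=\xi(x')$ for some $x'\in X_0$ with $\kappa_m(x')\le\kappa$. By Theorem~\ref{t.normal}, $\Phi=P'\circ\cH_{x'}$ with $\deg P'\le qD_0$. Hence $f^l(Y_{l+m}\cap A)\subset Z_m(x',P')$, which proves \eqref{e.porous}.

Consider one residue class modulo $m$, and list its elements in $[n,\infty)$ as $l_0<l_1<\cdots$. Let $v_s(y):=\#\{s'<s:f^{l_{s'}}y\in G\}$. The function $v_{s+1}$ is constant on the atoms of $\xi_{l_s}$. So by \eqref{e.porous},
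$$
\int_{Y_{l_{s+1}}}\kappa^{-v_{s+1}}\,d\mu_x\le\int_{Y_{l_s}}\kappa^{-v_s}\,d\mu_x\le\dots\le1\qquad\text{as long as }l_s<2n.
$$
Every point of $Y$ visits $G$ at least $\gamma n/m$ times during $[n,2n)$ along one of the $m$ residue classes. Therefore $\mu_x(Y)\le m\kappa^{\gamma n/m}$. This is the conclusion of (b), with $\alpha:=\gamma|\log\kappa|/(mq\lambda)$.
\end{proof}

\subsection{A Quantitative Sard Lemma}
Call $S\subset\R^k$ \emph{$\beta$-thin} if there is $R$ such that, for every $\rho\in(0,1)$, $S$ is covered by at most $R\rho^{-\beta}$ sets $\{|\psi|\le R\rho\}$ with $\psi\in\cF_R$. The corresponding sets $\{|\psi|\le2R\rho\}$ then cover the $\rho$-neighborhood of $S$.

\begin{lemma}\label{l.sard}
For every $\beta>0$ there is $r$ with the following property. If $\sigma$ is a $C^r$ map from an open subset of $\R^d$ to $\R^k$, then $\sigma(\{\rank D\sigma<k\})$ is a countable union of $\beta$-thin sets.
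\end{lemma}

\begin{proof}
Fix an integer $s\ge\max(2,d/\beta)$. We prove the statement for sources of dimension $n\le d$ and $r=q+ns$, by induction on $n$. Points are $\beta$-thin, which settles $n=0$.

Let $n\ge1$. Consider a point where the rank is $j<k$. After permuting the target coordinates and making a $C^r$ change of source coordinates, near this point we have
$$
\sigma(y,z)=(y,\tau_1(y,z),\dots,\tau_{k-j}(y,z)),\qquad y\in\R^j,\ z\in\R^{n-j}.
$$
Shrinking the neighborhood, we may assume that it is bounded and that $\tau:=\tau_1$ extends to a compactly supported $C^r$ function on $\R^n$. Countably many such neighborhoods cover the points of rank $j$. So it suffices to treat the set $Z$ of points of rank $j$ in one of them. Note that $\partial_z\tau=0$ on $Z$.

Let $Z'\subset Z$ be the set where $\partial_z^a\tau=0$ for all $1\le|a|<s$. Given $\rho$, choose $O(\rho^{-d/s})$ points $z_l$ which are $\rho^{1/s}$-dense in the range of $z$. If $(y,z)\in Z'$ and $|z-z_l|\le\rho^{1/s}$, Taylor's formula gives $|\tau(y,z)-\tau(y,z_l)|=O(\rho)$. The functions
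$$
\psi_l(u):=u_{j+1}-\tau(u_1,\dots,u_j,z_l)
$$
lie in a fixed $\cF_R$. So $\sigma(Z')$ is $\beta$-thin.

At a point of $Z\setminus Z'$, some $\partial_z^a\tau$ with $1\le|a|<s$ vanishes and has non-zero gradient. Thus $Z\setminus Z'$ is covered by finitely many $C^{r-s}$ hypersurfaces. The restriction of $\sigma$ to such a hypersurface still has rank less than $k$ at the points of $Z$. We conclude by the induction hypothesis, applied in countably many charts.
\end{proof}

\subsection{The Entropy Gap}
Let $Q:=[0,1]^d$. For any probability $\fm$ on $M$, put
$$
\bar h(\fm,\cP):=\limsup_{N\to\infty}\tfrac1NH_\fm(\cP^N).
$$

\begin{proposition}\label{p.gap}
Suppose $\mu$ is non-degenerate. There are $c(\mu)>0$ and an integer $r(\mu)$ such that, for every finite partition $\cP$ with $\mu(\partial\cP)=0$, some Borel set $X$ of full measure has the following properties.
\begin{enumerate}
\item If $\fm$ is carried by $X$, then $\bar h(\fm,\cP)\le h$.
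\item Let $\sigma:Q\to M$ be a $C^{r(\mu)}$ map whose image lies in a single set $W^u(x_0)$. If $\fm$ is carried by $X\cap\sigma(\{\rank D\sigma<k\})$, then $\bar h(\fm,\cP)\le h-c(\mu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use an elementary fact:
\begin{itemize}
\item[$(*)$] If $\fm$ is carried by a countable union of sets, each of which meets $O(e^{aN})$ elements of $\cP^N$, then $\bar h(\fm,\cP)\le a$.
\end{itemize}
Indeed, finitely many of these sets have a union of outer measure at least $1-\eps$, whence $H_\fm(\cP^N)\le aN+\eps N\log|\cP|+O(1)$. Item (1) follows from $(*)$ for any $X$ on which $-\frac1N\log\mu(\cP^N(y))$ has a limit at most $h$. By the Shannon--McMillan--Breiman theorem, this holds a.e.

For (2), take $\alpha$ and $K_j$ from Proposition~\ref{p.dichotomy}. Let $r(\mu)$ be given by Lemma~\ref{l.sard} for $\beta=\alpha/2$, and put $\eta:=\alpha\lambda/8$ and $c(\mu):=2\eta$. Let $X_{j,l}$ be the set of $y\in K_j$ such that for all $N\ge l$:
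\begin{enumerate}
\item[(i)] $\diam\xi_N(y)\le e^{-\lambda N}$;
\item[(ii)] $\mu_y(\xi_N(y)\cap K_j)\ge e^{-N(h+\eta)}$;
\item[(iii)] $\xi_N(y)$ meets at most $e^{\eta N}$ elements of $\cP^N$.
\end{enumerate}
The union of these sets has full measure. For (i) this is (P3). For (ii), use (P2) and the martingale theorem, which gives $\mu_y(K_j|\xi_N(y))\to1$ a.e.\ on $K_j$. For (iii), let $E_s:=\{y:\xi_s(y)\not\subset\cP(y)\}$. Then $\mu(E_s)\to0$, by (P3) and because $\mu(\partial\cP)=0$. The atom $\xi_N(y)$ meets at most $|\cP|^{s+v}$ elements of $\cP^N$, where $v:=\#\{n<N:f^ny\in E_s\}$. So (iii) follows from the ergodic theorem, with $s$ large.

Let $X\subset X_0\cap\bigcup X_{j,l}$ be a Borel set of full measure which satisfies (1), and whose points satisfy (P1) and the conclusion of Proposition~\ref{p.dichotomy}(b). By (P1), $X\cap W^u(x_0)$ is covered by countably many atoms $\xi(x)$ with $x\in X$. Fix one of them. It lies in an open disc of $W^u(x)$ which is embedded in $M$. Let $\varpi$ be a smooth retraction of a tubular neighborhood onto this disc, and extend $\sigma$ to a neighborhood of $Q$. The set
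$$
\cH_x\big(\xi(x)\cap\sigma(\{\rank D\sigma<k\})\big)
$$
consists of critical values of $\cH_x\circ\varpi\circ\sigma$. By Lemma~\ref{l.sard}, it is a countable union of $\alpha/2$-thin sets $S$.

Thus $\fm$ is carried by countably many sets $Y:=\xi(x)\cap\cH_x^{-1}(S)\cap X_{j,l}$. Let $N\ge l$. By (i), $\cH_x$ maps the atoms of $\xi_N$ which meet $Y$ into an $O(e^{-\lambda N})$-neighborhood of $S$. By thinness and Proposition~\ref{p.dichotomy}(b), their union meets $K_j$ in $\mu_x$-measure $O(e^{-\alpha\lambda N/2})=O(e^{-4\eta N})$. By (ii), there are $O(e^{N(h-3\eta)})$ such atoms. By (iii), $Y$ meets $O(e^{N(h-2\eta)})$ elements of $\cP^N$. Now apply $(*)$.
\end{proof}

\section{Limits of Yomdin Charts}\label{s.charts}

\subsection{Reparametrizations and Seeds}
For a $C^r$ map $F$ from $Q$ to the Euclidean space containing $M$, let $\|F\|_r:=\max_{1\le j\le r}\sup\|D^jF\|$. We use Yomdin's lemma in its classical form \cite{Yom}, \cite[\S3]{Gro}; see \cite{Bur1} for a full proof of the algebraic lemma behind it.

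\begin{lemma}[Yomdin--Gromov]\label{l.yomdin}
There is a constant $C_r$, depending only on $r$ and the dimensions, as follows. Suppose $\sup\|D^rF\|\le R$ with $R\ge1$, and let $B$ be a ball of radius one. Then $F^{-1}(B)$ is covered by the images of at most $C_rR^{d/r}$ maps $\theta:Q\to Q$ of class $C^r$ such that $\|D\theta\|\le\frac12$ and $\|F\circ\theta\|_r\le1$.
\end{lemma}

The bound $\frac12$ in place of $1$ is obtained by subdividing $Q$. Nothing is assumed or asserted about ranks.

\begin{definition}
Let $\nu$ be an invariant probability of a diffeomorphism $g$. A \emph{seed} for $(g,\nu)$ is a pair $(s,\zeta)$, where $s:Q\to M$ is $C^\infty$ and $\zeta$ is a probability on $Q$, such that $\fm:=s_*\zeta$ satisfies $\frac1T\sum_{j<T}g^j_*\fm\to\nu$ and
\begin{equation}\label{e.seed}
\int\lim_{\delta\to0}\liminf_{T\to\infty}-\tfrac1T\log\fm(B_T(x,\delta))\,d\fm(x)\ge h(g,\nu),
\end{equation}
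with Bowen balls taken for $g$. The seed is \emph{full} if $\fm=\nu$.
\end{definition}

Full seeds always exist: take a smooth surjection $s$ and any lift $\zeta$ of $\nu$. Then \eqref{e.seed} is the Brin--Katok formula \cite{BK}. Other seeds are needed only in \S\ref{s.open}.

\subsection{The Limiting Random Chart}

\begin{proposition}\label{p.limit}
Let $f_n\to f$ in $\Diff^\infty(M)$, let $\nu_n\to\mu$ be $f_n$-invariant probabilities, and let $(s_n,\zeta_n)$ be seeds for $(f_n,\nu_n)$. For every $r\ge2$ there are a finite partition $\cP$ with $\mu(\partial\cP)=0$, a compact set $\cC\subset C^{r-1}(Q,M)$ and a probability $\hmu$ on $\cC\times Q$ with the following properties. We write $x:=\sigma(t)$ for $(\sigma,t)\in\cC\times Q$, and $\Crit:=\{(\sigma,t):\rank D_t\sigma<i(x)\}$.
\begin{enumerate}
\item The law of $x$ is $\mu$.
\item There are $C,\chi>0$ such that $\hmu$-a.s., $\sup_Q\|D(f^{-l}\circ\sigma)\|\le Ce^{-\chi l}$ for all $l\ge0$.
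\item $\displaystyle\liminf_{n\to\infty}h(f_n,\nu_n)\le\liminf_{N\to\infty}\tfrac1NH_{\hmu}\big(\cP^N(x)\,|\,\sigma\big)+2dL/r$.
\item If the seeds are full, then $\displaystyle\limsup_{n\to\infty}\Lambda^+(f_n,\nu_n)\ge\Lambda^+(f,\mu)-dL\,\hmu(\Crit)$.
\item If every $s_n$ has rank less than $k$ everywhere, then so does $\hmu$-a.e.\ $\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Choice of constants.} Choose $p$ so large that
$$
J:=C_r(2e^{pL})^{d/r}\le e^{2dLp/r}.
$$
We consider $g=f_n$ with $n$ so large that $\|Dg\|\le e^L$. The constants $\eps,C,\chi,C_1$ below do not depend on $n$. Extend $g^p$ to a neighborhood of $M$ by the nearest point projection. If $\sigma:Q\to M$ and $\|\sigma\|_r\le\eps\le1$, the chain rule gives
$$
\|D^r(g^p\circ\sigma)\|\le e^{pL}\eps+O(\eps^2).
$$
Fix $\eps$ so that this is at most $2e^{pL}\eps$. Fix $\cP$ with $\mu(\partial\cP)=0$ and diameter less than $\eps e^{-pL}$. Given such a $\sigma$ and $V\in\cP$, apply Lemma~\ref{l.yomdin} to $\eps^{-1}g^p\circ\sigma$. We get a family $\Theta(\sigma,V)$ of at most $J$ maps $\theta$, whose images cover $\sigma^{-1}(V)$, such that $\|D\theta\|\le\frac12$ and $\|g^p\circ\sigma\circ\theta\|_r\le\eps$.

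\smallskip
\noindent\emph{Step 2: The process of charts.} Write $(\nu,s,\zeta)$ for $(\nu_n,s_n,\zeta_n)$. On the probability space $(Q,\zeta)$ we define maps $\sigma_j$ and points $t_j$, as functions of $t\in Q$, such that
$$
x_j:=\sigma_j(t_j)=g^j(s(t)).
$$
Cover $Q$ by the images of finitely many homotheties $\theta:Q\to Q$ with $\|s\circ\theta\|_r\le\eps$. Choose one of them, $\theta_{-1}$, and $t_0$ with $\theta_{-1}(t_0)=t$. Put $\sigma_0:=s\circ\theta_{-1}$. Inductively, if $p$ divides $j$, choose $\theta_j\in\Theta(\sigma_j,\cP(x_j))$ and $t_{j+1}$ with $\theta_j(t_{j+1})=t_j$. Otherwise let $\theta_j:=\mathrm{id}$ and $t_{j+1}:=t_j$. In both cases put
$$
\sigma_{j+1}:=g\circ\sigma_j\circ\theta_j.
$$
These choices are Borel if we always take the first available map and the lexicographically smallest point. Each $\theta_j$ takes finitely many values.

We have $\|\sigma_j\|_r\le\eps$ when $p$ divides $j$. Every other $\sigma_j$ equals $g^{-l}\circ\sigma_{j+l}$, where $j+l$ is the next multiple of $p$. So all the $\sigma_j$ lie in a bounded subset of $C^r(Q,M)$ which does not depend on $n$. Let $\cC$ be its closure in $C^{r-1}(Q,M)$. Since $g^{-l}\circ\sigma_j=\sigma_{j-l}\circ\theta_{j-l}\circ\dots\circ\theta_{j-1}$, we have, with $\chi:=\frac1p\log2$,
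\begin{equation}\label{e.back}
\sup_Q\|D(g^{-l}\circ\sigma_j)\|\le Ce^{-\chi l}\qquad(0\le l\le j).
\end{equation}
Let $\hnu^T$ be the average of the laws of $(\sigma_j,t_j)$ over $0\le j<T$.

\smallskip
\noindent\emph{Step 3: Entropy.} Let $a_j:=H_\zeta(\theta_{-1},\dots,\theta_{j-1})$. By \eqref{e.back}, for each $\delta>0$ there is $l$ such that, for all $T$, two parameters $t,t'$ with the same $\theta_{-1},\dots,\theta_{T+l-1}$ satisfy $s(t')\in B_T(s(t),\delta)$. So \eqref{e.seed} and Fatou's lemma give
\begin{equation}\label{e.a}
\liminf_{T\to\infty}a_T/T\ge h(g,\nu).
\end{equation}
The maps $\theta_{-1},\dots,\theta_{j-1}$ determine $\sigma_j$. Given these maps and the name $\cP_g^N(x_j)$ of $x_j$ under $g$, there are at most $J^{\lceil N/p\rceil}$ possibilities for $(\theta_j,\dots,\theta_{j+N-1})$. Hence
$$
a_{j+N}-a_j\le H_\zeta\big(\cP_g^N(x_j)\,|\,\sigma_j\big)+\lceil N/p\rceil\log J.
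$$
Sum over $0\le j<T$. The left sides add up to at least $N(a_T-a_N)$, and $a_N\le a_0+N\log(J|\cP|)$. Conditional entropy is concave in the joint law, so
\begin{equation}\label{e.entropy}
\frac{a_T-a_0-N\log(J|\cP|)}T\le\frac1NH_{\hnu^T}\big(\cP_g^N(x)\,|\,\sigma\big)+\frac{2dL}r+\frac{\log J}N.
\end{equation}

\smallskip
\noindent\emph{Step 4: Exponents.} Suppose the seed is full, so that $x_0$ has law $\nu$. On $T_{x_0}M$ define
$$
G_j:=\sum_{l=0}^j(D_{x_0}g^l)^*D_{x_0}g^l,\qquad b_j:=\tfrac12\log\det G_j.
$$
The sequence $b_j$ is non-negative, non-decreasing and uniformly $O(j)$. If $e_1,\dots,e_d$ is a basis adapted to the Oseledets splitting, then $\frac1{2j}\log\langle G_je_a,e_a\rangle\to\max(\lambda^a(x_0),0)$. Hadamard's inequality and Fatou's lemma give
\begin{equation}\label{e.b}
\limsup_{T\to\infty}\frac1T\int b_T\,d\zeta\le\Lambda^+(g,\nu).
\end{equation}

Let $U:=D_{t_j}(g^{-j}\circ\sigma_j):\R^d\to T_{x_0}M$. By \eqref{e.back}, $U^*G_jU\le C_1I$, where $C_1:=C^2/(1-e^{-2\chi})$. Equivalently, $UU^*\le C_1G_j^{-1}$. With $F:=D_{x_0}g^{j+N}$ and $N\ge1$ we have $G_{j+N}\ge G_j+F^*F$. Therefore
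$$
\frac{\det G_{j+N}}{\det G_j}\ge\det(I+FG_j^{-1}F^*)\ge\det\big(I+C_1^{-1}(FU)(FU)^*\big).
$$
Note that $FU=D_{t_j}(g^N\circ\sigma_j)$. Thus $b_{j+N}-b_j\ge\Psi_{g,N}(\sigma_j,t_j)$, where
$$
\Psi_{g,N}(\sigma,t):=\tfrac12\log\det\big(I+C_1^{-1}AA^*\big),\qquad A:=D_t(g^N\circ\sigma).
$$
This function is non-negative, and continuous in $(g,\sigma,t)$. Summing over $j<T$,
\begin{equation}\label{e.exponent}
\frac1N\int\Psi_{g,N}\,d\hnu^T\le\frac1T\int b_{T+N}\,d\zeta.
\end{equation}

\smallskip
\noindent\emph{Step 5: Passage to the limit.} By \eqref{e.a}, \eqref{e.b} and the definition of a seed, for each $n$ there is $T_n\ge n$ such that for all $T\ge T_n$:
\begin{itemize}
\item the law of $x$ under $\hnu_n^T$ is $\frac1n$-close to $\nu_n$, in a fixed metric for the weak-$*$ topology;
\item $(a_T-a_0)/T\ge h(f_n,\nu_n)-\frac1n$;
\item if the seed is full, $\frac1T\int b_T\,d\zeta_n\le\Lambda^+(f_n,\nu_n)+\frac1n$.
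\end{itemize}
Pass to a subsequence along which $\hnu_n:=\hnu_n^{T_n}$ converges, and call the limit $\hmu$. Item (1) is clear. Item (2) holds because, for fixed $l$, the closed condition \eqref{e.back} has $\hnu_n$-probability at least $1-l/T_n$. Item (5) holds because each $\sigma_j$ factors through $s_n$, and an upper bound on the rank is a closed condition.

For (3), fix $N$ and a finite partition $\mathcal R$ of $\cC$ whose boundary is null for the law of $\sigma$ under $\hmu$. Since $\mu(\partial\cP)=0$ and $f_n\to f$,
$$
H_{\hnu_n}\big(\cP_{f_n}^N(x)\,|\,\sigma\big)\le H_{\hnu_n}\big(\cP_{f_n}^N(x)\,|\,\mathcal R(\sigma)\big)\longrightarrow H_{\hmu}\big(\cP^N(x)\,|\,\mathcal R(\sigma)\big).
$$
The infimum of the right side over $\mathcal R$ is $H_{\hmu}(\cP^N(x)|\sigma)$. So (3) follows from \eqref{e.entropy}.

For (4), inequality \eqref{e.exponent} gives $\frac1N\int\Psi_{f,N}\,d\hmu\le\limsup_n\Lambda^+(f_n,\nu_n)$ for all $N$. By (2), the image of $D_t\sigma$ is a.s.\ contained in $E^u(x)$. Outside $\Crit$ it is therefore equal to $E^u(x)$, and then
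$$
\Psi_{f,N}(\sigma,t)\ge\log|\det(Df^N|_{E^u(x)})|-\mathrm{const}(\sigma,t).
$$
So $\liminf_N\frac1N\Psi_{f,N}\ge\Lambda^+(x)$ a.e.\ outside $\Crit$. Since $\Psi_{f,N}\ge0$ and $\Lambda^+(x)\le dL$, Fatou's lemma gives (4).
\end{proof}

\begin{remark}\label{r.usc}
Apply (3) to subsequences, drop the conditioning, and let $r\to\infty$. This gives $\limsup h(f_n,\nu_n)\le h(f,\mu)$, the upper semi-continuity due to Newhouse \cite{New}. In particular, MME and equilibrium measures exist.
\end{remark}

\section{Deducing SPR from Non-Degeneracy}\label{s.SPR}

\subsection{Continuity of Exponents (Theorem~\ref{t.continuity})}

\begin{lemma}\label{l.crit}
In the setting of Proposition~\ref{p.limit}, suppose that a.e.\ ergodic component of $\mu$ is non-degenerate, and that $h(f_n,\nu_n)\to h(f,\mu)$. Let $\hmu_r$ be the measure obtained for the smoothness $r$. Then $\liminf_{r\to\infty}\hmu_r(\Crit)=0$.
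\end{lemma}

\begin{proof}
Let $e:=\lim\frac1n\sum_{j<n}\delta_{f^{-j}x}$ be the ergodic component of $x$. Its law is the ergodic decomposition of $\mu$, whatever $r$ is, and the conditional law of $x$ given $e$ is $e$. By Proposition~\ref{p.limit}(2), a.s.\ $\sigma(Q)\subset W^u(x)$. So all points of $\sigma(Q)$ have the same backward averages, and $e$ is a.s.\ a function of $\sigma$.

Fix $r$ and the corresponding $\cP$. Let $\omega:=(\sigma,1_{\Crit})$, and let $\fm_\omega$ be the conditional law of $x$ given $\omega$. Then
$$
H_{\hmu_r}(\cP^N(x)|\sigma)\le\log2+\int H_{\fm_\omega}(\cP^N)\,d\hmu_r.
$$
Since $\frac1NH_{\fm_\omega}(\cP^N)\le\log|\cP|$, Fatou's lemma and Proposition~\ref{p.limit}(3) give
\begin{equation}\label{e.total}
h(f,\mu)\le\int\bar h(\fm_\omega,\cP)\,d\hmu_r+2dL/r.
\end{equation}
Define two measurable functions of $e$:
$$
\Delta_r(e):=h(f,e)-\mathbb E_{\hmu_r}\big[\bar h(\fm_\omega,\cP)\,\big|\,e\big],\qquad\tau_r(e):=\hmu_r(\Crit\,|\,e).
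$$
Almost every $e$ is non-degenerate and satisfies $e(\partial\cP)=0$. Fix such an $e$, and let $X$ be the set given by Proposition~\ref{p.gap} for $e$ and $\cP$. Because $e$ is a function of $\omega$, the conditional average of $\fm_\omega$ given $e$ equals $e$. So conditionally on $e$, a.e.\ $\fm_\omega$ is carried by $X$. When $\omega=(\sigma,1)$, it is also carried by $\sigma(\{\rank D\sigma<i(e)\})$. Proposition~\ref{p.gap} now shows that for a.e.\ $e$,
$$
\Delta_r(e)\ge0\ \text{ for all }r,\qquad\Delta_r(e)\ge c(e)\,\tau_r(e)\ \text{ for all }r>r(e).
$$
The mean of $h(f,e)$ is $h(f,\mu)$, so by \eqref{e.total} the mean of $\Delta_r$ is at most $2dL/r$. Hence $\Delta_r\to0$ a.e.\ as $r\to\infty$ along the squares. It follows that $\tau_r\to0$ a.e.\ along the squares, and we conclude by bounded convergence. No measurability of $c(e)$, $r(e)$ or $X$ in $e$ has been used.
\end{proof}

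Let $\Lambda^j:=\lambda^1+\dots+\lambda^j$, with $\Lambda^0:=0$. By the subadditive ergodic theorem,
\begin{align*}
\Lambda^j(f,\mu)&=\inf_n\tfrac1n\int\log\|\wedge^jDf^n\|\,d\mu,\\
\Lambda^+(f,\mu)&=\inf_n\tfrac1n\int\log\max_{0\le j\le d}\|\wedge^jDf^n\|\,d\mu.
\end{align*}
So these functions are upper semi-continuous in $(f,\mu)$.

\begin{proof}[Proof of Theorem~\ref{t.continuity}]
It suffices to consider a subsequence along which $\Lambda^+(f_n,\nu_n)$ converges. The limit is at most $\Lambda^+(f,\mu)$ by semi-continuity. It is at least $\Lambda^+(f,\mu)$ by Proposition~\ref{p.limit}(4) and Lemma~\ref{l.crit}, applied with full seeds.
\end{proof}

\subsection{The SPR Property (Theorems~\ref{t.SPR} and~\ref{t.equilibrium}, First Parts)}\label{s.proofA}
We use the following criterion \cite[Thm 3.1 and Remark 3.5]{BCS3}.

\begin{theorem}[Buzzi--Crovisier--Sarig]\label{t.criterion}
The map $f$ is SPR for $\phi$ if there is $\chi>0$ with the following property. Whenever ergodic measures $\nu_n$ converge to some $\mu$, and their pressures converge to the supremum of all pressures,
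\begin{enumerate}
\item[(EH)] there is $k$ such that $\lambda^k(x)>\chi$ and $\lambda^{k+1}(x)<-\chi$ for $\mu$-a.e.\ $x$;
\item[(EC)] $\Lambda^+(f,\nu_n)\to\Lambda^+(f,\mu)$.
\end{enumerate}
\end{theorem}

We have assumed neither a common unstable dimension nor a uniform bound on the exponents. The next lemma, a variant of one in \cite[\S3.3]{BCS3}, supplies both.

\begin{lemma}\label{l.index}
Let $f_n\to f$, and let $\nu_n\to\mu$ be ergodic for $f_n$, with $h(f_n,\nu_n)\to h(f,\mu)$. Suppose a.e.\ ergodic component of $\mu$ is hyperbolic and non-degenerate. Then $i(x)$ is $\mu$-a.e.\ equal to a constant $0<k<d$, and
$$
\liminf\lambda^k(\nu_n)\ge\lambda^k(\mu)>0>\lambda^{k+1}(\mu)\ge\limsup\lambda^{k+1}(\nu_n).
$$
\end{lemma}

\begin{proof}
Consider a subsequence along which $i(\nu_n)$ is a constant $k$. By Theorem~\ref{t.continuity} and semi-continuity,
$$
\Lambda^+(f,\mu)=\lim\Lambda^k(f_n,\nu_n)\le\Lambda^k(f,\mu).
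$$
Since $\Lambda^k(x)\le\Lambda^+(x)$, equality holds $\mu$-a.e. By hyperbolicity, $i(x)=k$ a.e. So $k$ does not depend on the subsequence, and $\Lambda^k(f_n,\nu_n)\to\Lambda^k(f,\mu)$. By Remark~\ref{r.positive}, $0<k<d$. The inequalities now follow from the upper semi-continuity of $\Lambda^{k-1}$ and $\Lambda^{k+1}$.
\end{proof}

Suppose that all ergodic equilibrium measures of $\phi$ are hyperbolic and non-degenerate. Theorem~\ref{t.SPR} is the case $\phi=0$. Let $\nu_n\to\mu$ be as in Theorem~\ref{t.criterion}. By Remark~\ref{r.usc} and the continuity of $\phi$, the measure $\mu$ is an equilibrium measure and $h(f,\nu_n)\to h(f,\mu)$. Almost every ergodic component of $\mu$ is an equilibrium measure too. So Theorem~\ref{t.continuity} gives (EC), and Lemma~\ref{l.index} shows that $i(x)$ is constant $\mu$-a.e.

Moreover, there is $\chi>0$ such that no ergodic equilibrium measure has an exponent in $[-\chi,\chi]$. Otherwise some convergent sequence of such measures would have an exponent tending to zero, contrary to Lemma~\ref{l.index}. This gives (EH), and $f$ is SPR for $\phi$. \qed

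\subsection{Openness (Theorem~\ref{t.SPR}, Second Part)}\label{s.open}
Let $f$ satisfy the hypothesis of Theorem~\ref{t.SPR}. Suppose that $f_n\to f$, and that $f_n$ has an ergodic MME $\nu_n$ which is non-hyperbolic or degenerate. We may assume that $\nu_n\to\mu$.

By Katok's theorem (\cite{Kat}; see \cite{ACW} for any dimension), the entropy of a hyperbolic ergodic measure is approximated by the entropies of horseshoes. These persist under perturbation, so $\liminf\htop(f_n)\ge\htop(f)$. By Remark~\ref{r.usc}, $\mu$ is an MME of $f$ and $h(f_n,\nu_n)\to h(f,\mu)$. By Lemma~\ref{l.index}, $i(x)=k$ for $\mu$-a.e.\ $x$, and for large $n$ the measure $\nu_n$ is hyperbolic with $i(\nu_n)=k$. So $\nu_n$ is degenerate.

By Proposition~\ref{p.dichotomy}(a), for $\nu_n$-a.e.\ $x$ the conditional measure $(\nu_n)_x$ charges some smoothly embedded $(k-1)$-dimensional cube $S$. Choose $x$ so that Lemma~\ref{l.local} applies as well, and so that $(\nu_n)_x$-a.e.\ point has forward orbit equidistributed for $\nu_n$. Take $S'\subset S$ from that lemma. Let $s_n$ map $Q$ smoothly onto $S$, and let $\zeta_n$ be a lift of $(\nu_n)_x(\,\cdot\,|S')$. Then $(s_n,\zeta_n)$ is a seed of rank less than $k$. By Proposition~\ref{p.limit}(5), $\hmu_r(\Crit)=1$ for every $r$. This contradicts Lemma~\ref{l.crit}. \qed

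\section{Checking Non-Degeneracy}\label{s.checking}

\subsection{Entropy-Hyperbolic Diffeomorphisms (Theorem~\ref{t.EH})}
Assume \eqref{e.EH}, and let $\mu$ be an ergodic MME. Its entropy is positive, so $i(\mu)\ge1$. By Lemma~\ref{l.local}, for a.e.\ $x$ every disc of positive $\mu_x$-measure has entropy $\htop(f)$, hence dimension at least $k$. In particular $i(\mu)\ge k$. The same argument for $f^{-1}$ gives at least $d-k$ negative exponents. So $\mu$ is hyperbolic and $i(\mu)=k$. A hypersurface of $W^u(x)$ is a countable union of $(k-1)$-discs, so it is $\mu_x$-null. \qed

\subsection{Measures with Large Entropy}\label{s.large}
The next lemma shows that the hypotheses of Theorems~\ref{t.SPR} and~\ref{t.continuity} follow from those of \cite{BLT} quoted in \S\ref{s.history}.

\begin{lemma}
Let $\mu$ be ergodic with $k:=i(\mu)\ge1$. If $h(f,\mu)>\Lambda^{k-1}(f,\mu)$, then $\mu$ is non-degenerate. If $h(f,\mu)>\lambda_{\sec}(f)$, then $\mu$ is hyperbolic and non-degenerate.
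\end{lemma}

\begin{proof}
By the Ledrappier--Young formula \cite{LY2}, $h(f,\mu)=\sum_{j\le k}\gamma_j\lambda^j(\mu)$, where $0\le\gamma_j\le1$ and $\sum\gamma_j$ is the pointwise dimension of $\mu_x$. If $\mu$ is degenerate, this dimension is at most $k-1$, so $h(f,\mu)\le\Lambda^{k-1}(f,\mu)$.

Now let $h(f,\mu)>\lambda_{\sec}(f)$. By Ruelle's inequality, $k<d$ and $h(f,\mu)\le\Lambda^k(f,\mu)\le\lambda_k(f)$. So $\lambda_k(f)$ is the only rate above $\lambda_{\sec}(f)$, and
$$
\Lambda^j(f,\mu)\le\lambda_j(f)<h(f,\mu)\le\Lambda^k(f,\mu)\qquad(j\ne k,\ 0\le j<d).
$$
Taking $j=k-1$ gives non-degeneracy. Taking $j=k+1$ gives $\lambda^{k+1}(\mu)<0$ if $k<d-1$. If $k=d-1$, use Ruelle's inequality for $f^{-1}$.
\end{proof}

\subsection{Generic Diffeomorphisms (Theorem~\ref{t.generic})}\label{s.generic}
Call a hyperbolic point $p$ of period $\ell$ \emph{non-resonant} if the eigenvalues $\kappa_1,\dots,\kappa_d$ of $D_pf^\ell$ satisfy $\kappa^a:=\prod\kappa_j^{a_j}\ne1$ for all $a\in\Z^d\setminus\{0\}$. This property passes to multiples of $\ell$, and it implies that the eigenvalues are simple.

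By Sternberg's theorem \cite{Ste}, $f^\ell$ is then linear in a $C^\infty$ chart around $p$. The restriction of this chart to the local unstable manifold extends to a linearization $\cH_p:W^u(p)\to E^u(p)$, which is unique once we require $D_p\cH_p=\mathrm{id}$. Call $z\in W^u(p)$ \emph{cyclic} if no coordinate of $\cH_p(z)$ in a complex eigenbasis vanishes.

\begin{definition}
$\cG$ is the set of Kupka--Smale diffeomorphisms such that every periodic point $p$ is non-resonant and every $z\in W^u(p)\cap W^s(p)\setminus\{p\}$ is cyclic.
\end{definition}

\begin{lemma}
$\cG$ is residual in $\Diff^\infty(M)$.
\end{lemma}

\begin{proof}
A given relation $\kappa^a=1$ is destroyed robustly by a small change of the derivative along the periodic orbit. So the Kupka--Smale maps with only non-resonant periodic points form a residual set $\cG_0$.

The linearization $\cH_p$ exists, and depends continuously on $f$, as long as no unstable eigenvalue is a product of two or more unstable eigenvalues. This is an open condition. Let $\mathcal U_n$ be the set of $f$ such that, for every point $p$ of period at most $n$:
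\begin{itemize}
\item $p$ is hyperbolic, has simple eigenvalues, and satisfies this open condition;
\item the closed intrinsic balls of radius $n$ around $p$ in $W^u(p)$ and $W^s(p)$ meet transversally, and their intersection points other than $p$ are cyclic.
\end{itemize}
This set is open, and $\cG=\cG_0\cap\bigcap_n\mathcal U_n$. It remains to approximate $f\in\cG_0$ by elements of $\mathcal U_n$.

There are finitely many intersection points to consider, and all intersection points for nearby maps are among their continuations. So it suffices to make one of them, $z$, cyclic by an arbitrarily small perturbation. Take a closed ball $B$ around $z$ which meets the closure of the orbit of $z$ only at $z$. Take a cyclic point $z'\in W^u(p)$ very close to $z$ in $W^u(p)$. Let $\psi$ be a diffeomorphism close to the identity and supported in $B$, with $\psi(z')=z$. The map $f\circ\psi$ agrees with $f$ near the orbit of $p$, near the points $f^{-j}z'$, and near the points $f^jz$, for $j\ge1$. So $z'$ is the continuation of $z$, and $\cH_p(z')$ is unchanged.
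\end{proof}

\begin{proposition}\label{p.generic}
Let $f\in\cG$, and let $\mu$ be an ergodic equilibrium measure of a H\"older continuous potential $\phi$. If $\mu$ is hyperbolic with positive entropy, then it is non-degenerate.
\end{proposition}

\begin{proof}
We use the coding of \cite{Sar2,BO,BCS1}, as stated in \cite[Thm 10.5]{BCS3}. It provides an irreducible countable Markov shift $\Sigma$ and a H\"older continuous map $\pi:\Sigma\to M$ which semi-conjugates the shift to $f$, such that:
\begin{itemize}
\item $\pi$ is finite-to-one on the sequences in which some symbol repeats infinitely often in the past and some symbol repeats infinitely often in the future.
\item $\mu$ has an ergodic lift $\widetilde\mu$. Every ergodic measure on $\Sigma$ projects to a hyperbolic measure with the same entropy and with unstable dimension $i(\mu)$.
\item For every $\underline y\in\Sigma$ there is a splitting $T_{\pi(\underline y)}M=E^s(\underline y)\oplus E^u(\underline y)$ into spaces which are exponentially contracted in the future and in the past, respectively.
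\end{itemize}
Thus $\widetilde\mu$ is an equilibrium measure of $\phi\circ\pi$. Let $C_m(\underline x):=\{\underline y:y_j=x_j\ \forall j<m\}$. The conditional measures of $\widetilde\mu$ on the sets $C_0(\underline x)$ have full support. For $\phi=0$ this is because $\widetilde\mu$ is a Markov measure charging every edge \cite[Thm 6.6]{BCS3}. In general, by \cite{BS}, every allowed symbol has positive conditional probability given the past; see \cite[\S B.2]{BCS3}, applied to the inverse shift.

Assume by contradiction that $\mu$ is degenerate.

\smallskip
\noindent\emph{Step 1: A smooth function which vanishes on all futures.} Take a $\widetilde\mu$-typical $\underline x$, let $x:=\pi(\underline x)$, and let $P$ be given by Proposition~\ref{p.dichotomy}(a). Since $\pi$ is H\"older, the diameter in $M$ of $f^{-n}\pi(C_0(\underline x))$ decays exponentially. The sizes of the Pesin charts along the orbit of $x$ can be taken to decay more slowly. So for large $n$ this set lies in a local unstable manifold. Hence $\pi$ maps $C_0(\underline x)$ continuously into $W^u(x)$, and $\pi(C_m(\underline x))\subset\xi(x)$ for some $m\ge0$.

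Almost every $y$ lies in $\supp\mu_y$. By the full support property, $\pi(\underline y)\in\supp\mu_x$ for a dense set of $\underline y\in C_m(\underline x)$. So $P\circ\cH_x\circ\pi=0$ on $C_m(\underline x)$. Shifting by $m$, we obtain a past $\underline x^-$, a Pesin unstable manifold $W$, and a $C^\infty$ function $\Phi$ on $W$ as follows. The Taylor series of $\Phi$ is non-zero at every point, and $\Phi\circ\pi$ vanishes on all sequences with past $\underline x^-$.

\smallskip
\noindent\emph{Step 2: A homoclinic orbit.} Since $\Sigma$ is irreducible with positive entropy, there are two different loops $v,w$ of the same length $\ell$ at the last symbol of $\underline x^-$. Put $g:=f^\ell$. With a dot marking time zero, let
\begin{align*}
p&:=\pi(v^\infty.\,v^\infty),& z&:=\pi(v^\infty.\,wv^\infty),\\
y&:=\pi(\underline x^-.\,v^\infty),& y_n&:=\pi(\underline x^-.\,v^nwv^\infty).
\end{align*}
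Then $p$ is a hyperbolic fixed point of $g$ with $\dim E^u(p)=\dim W$, and $z\in W^u(p)\cap W^s(p)$. Also $z\ne p$, since otherwise infinitely many shifts of $v^\infty.\,wv^\infty$ would project to $p$. So $z$ is cyclic. The manifolds $W$ and $W^s(p)$ meet transversally at $y$, because their tangent spaces contain the two summands of the splitting at $\underline x^-.\,v^\infty$.

Choose linearizing coordinates $(u,s)\in E^u(p)\times E^s(p)$, so that $g(u,s)=(Au,Bs)$ on a small neighborhood $U$ of $p$. Fix $n_0$ such that $\pi$ maps into $U$ every sequence of the form $\cdots v^{n_0}.\,v^{n_0}\cdots$. Put $y':=g^{n_0}y$ and $y_n':=g^{n_0}y_{n+2n_0}$. Then $u(y')=0$, and $g^jy_n'\in U$ for $0\le j\le n$. By continuity of $\pi$,
$$
u_n:=A^nu(y_n')=u(g^ny_n')\longrightarrow u_*:=u(g^{-n_0}z)=\cH_p(g^{-n_0}z).
$$
No eigen-coordinate of $u_*$ vanishes.

\smallskip
\noindent\emph{Step 3: The contradiction.} By transversality, $u$ is a coordinate on $g^{n_0}W$ near $y'$. Write $\Phi\circ g^{-n_0}=\Psi(u)$ there. Since $y_n'\to y'$ in this manifold, $\Psi(A^{-n}u_n)=0$ for all large $n$.

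Let $\sum c_au^a\ne0$ be the Taylor series of $\Psi$ at $0$ in complex eigen-coordinates, and let $\kappa$ now denote the vector of eigenvalues of $A$. The number $\rho:=\max\{|\kappa^{-a}|:c_a\ne0\}$ is attained on a finite non-empty set $I$ of indices with $c_a\neq0$. Taylor's formula of sufficiently high order gives
$$
0=\rho^{-n}\Psi(A^{-n}u_n)=\sum_{a\in I}c_au_*^a\,(\kappa^{-a}/\rho)^n+o(1).
$$
The numbers $\kappa^{-a}/\rho$, $a\in I$, have modulus one, and they are distinct by non-resonance. Multiply by $(\kappa^{-b}/\rho)^{-n}$ for some $b\in I$ and average over $n$. This gives $c_bu_*^b=0$, a contradiction.
\end{proof}

If $f$ is SPR, every ergodic MME charges a Pesin block and is therefore hyperbolic. For $f\in\cG$ with positive entropy, the converse follows from Proposition~\ref{p.generic} and Theorem~\ref{t.SPR}. This proves Theorem~\ref{t.generic}. The proposition also gives the second part of Theorem~\ref{t.equilibrium}. \qed

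\section{Examples}\label{s.examples}

\subsection{Weakly Coupled Surface Diffeomorphisms}\label{s.products}
Let $f_1,f_2$ be any $C^\infty$ surface diffeomorphisms with positive entropy. We claim that \emph{every diffeomorphism $C^\infty$-close to $f:=f_1\times f_2$ is SPR}.

Let $\mu$ be an ergodic MME of $f$. Its marginals are ergodic MME of $f_1$ and $f_2$, so $\mu$ is hyperbolic. These marginals are Bernoulli up to a period \cite{Sar1}. So for a suitable $p$, each $f^p$-ergodic component of $\mu$ is a joining of two Bernoulli systems, and its entropy is the sum of theirs. For independent generators $\cP_1,\cP_2$ of these systems, this forces $H(\cP_1^N\vee\cP_2^N)=H(\cP_1^N)+H(\cP_2^N)$ for all $N$. So the joining is the product. Its unstable conditional measures are products of non-atomic measures, and by Fubini's theorem they give no mass to smooth curves. Thus Theorem~\ref{t.SPR} applies.

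By contrast, the condition $\htop(f)>\lambda_{\sec}(f)$ fails whenever $\htop(f_1)+\htop(f_2)\le\lambda_1(f_1)$.

\subsection{Hyperbolic MME without SPR (Proposition~\ref{p.example})}\label{s.example}
Let $F:S^2\to[-1,1]$ be a Morse function with two minima at level $-1$, one saddle at level $0$, and one maximum at level $1$. Let $X_F$ be its Hamiltonian vector field. The period of the circle $\{F=c\}$ tends to infinity as $c\downarrow0$. So there are levels $c_n\downarrow0$ in $(0,1)$ whose circles $\Gamma_n$ have integer periods $T_n$. Identify $\Gamma_n$ with $\R/T_n\Z$ using the flow.

Choose a $C^\infty$ function $a$ on $[-1,1]$ whose zeros are exactly $0$ and the $c_n$, with $a'(c_n)\ne0$. Choose a $C^\infty$ function $b$ on $S^2$ which vanishes outside disjoint annuli around the $\Gamma_n$, and which equals $\eps_n\sin2\pi t$ on $\Gamma_n$. This is possible if $\eps_n>0$ decreases fast enough. Let $g_0$ and $g_1$ be the time-one maps of $X_F+a(F)\nabla F$ and $bX_F$, and put $g:=g_1\circ g_0$.

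The map $g_1$ preserves $F$. So $F$ is strictly monotone along every orbit of $g$, except at the critical points, on the $\Gamma_n$, and on $\{F=0\}$. On $\{F=0\}$ only the saddle is recurrent. The critical points are hyperbolic fixed points, because $a(0)=0$ and $a(\pm1)\ne0$. On $\Gamma_n$ the recurrent points form the two periodic orbits $t\in\Z$ and $t\in\Z+\frac12$. Their multipliers are
$$
e^{\pm2\pi\eps_nT_n}\qquad\text{and}\qquad\exp\Big(a'(c_n)\int_{\Gamma_n}|\nabla F|^2\,dt\Big),
$$
so they are hyperbolic. Thus $g$ has infinitely many ergodic measures, and each is carried by a hyperbolic periodic orbit. In particular $\htop(g)=0$.

Let $A$ be a hyperbolic automorphism of $\mathbb T^{d-2}$, and let $f:=A\times g$. All invariant measures of $f$ are hyperbolic, and $\htop(f)=\htop(A)>0$. The product of Haar measure with any periodic measure of $g$ is an ergodic MME. There are infinitely many of these, so $f$ is not SPR. \qed

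\end{document}
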